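\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}\newcommand{\hol}{\mathcal O}
\newcommand{\fM}{\mathfrak M}\newcommand{\s}{\sigma}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Topologically trivial automorphisms]{Topologically trivial automorphisms of Calabi--Yau threefolds: an involution isotopic to the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}
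\keywords{Calabi--Yau threefolds, cohomologically trivial automorphisms, rigidified manifolds, Teichm\"uller space, genus two fibrations}
\subjclass[2020]{14J50, 14J32, 32G15, 57R52, 57R65}

\begin{abstract}
We show that a simply connected projective Calabi--Yau threefold can have a nontrivial automorphism which is $C^\infty$-isotopic to the identity. Thus Calabi--Yau threefolds, unlike K3 surfaces, need not be rigidified.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a compact complex manifold $X$ one has the chain of groups
\[
\Aut^0(X)\subset\Aut_*(X)\subset\Aut_\ZZ(X)\subset\Aut_\QQ(X).
\]
Here $\Aut^0$ is the identity component of $\Aut(X)$, and $\Aut_*$ consists of the automorphisms which are $C^\infty$-isotopic to the identity. The last two groups act trivially on integral, respectively rational, cohomology. Following Catanese \cite{Cat13}, a manifold without vector fields is called \textbf{rigidified} if $\Aut_*(X)$ is trivial. This property is needed for Teichm\"uller space to be a fine moduli space, and it is a main motive for the study of the larger groups.

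The model case is that of K3 surfaces, where $\Aut_\QQ$ is already trivial \cite{BR75}. The same holds for generalized Kummer manifolds \cite{Og20}. For K\"ahler properly elliptic surfaces, $\Aut_\QQ$ is the subject of a series of papers, most recently by Catanese and Sch\"utt \cite{CS26}. When $p_g>0$ and $\chi>0$ it consists of translations along the fibres, and it is trivial if there is a section. Automorphisms in $\Aut_*\setminus\Aut^0$ were found on non-K\"ahler threefolds by Meersseman \cite{Me17}, and on rational surfaces by Catanese and Liu \cite{CL21}. We know of no earlier example on a Calabi--Yau manifold.

Our main result is that the K3 theorem fails in dimension three, even in its weakest form.

\begin{thm}\label{main}
There is a smooth simply connected projective threefold $X$ with trivial canonical bundle and $h^{1,1}=h^{2,1}=2$ which has an involution $\s\neq\mathrm{id}$ that is $C^\infty$-isotopic to the identity.

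The threefold $X$ is fibred in abelian surfaces over $\PP^1$, with a section, and $\s$ is the inversion on the fibres.
\end{thm}

Such a threefold has no vector fields, so $\s\notin\Aut^0(X)$.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item No small deformation of $X$ is rigidified.
\item There is a holomorphic fibre bundle over $\CC^*$ with fibre $X$ which is differentiably but not holomorphically trivial. Hence neither level structures on cohomology nor Teichm\"uller markings yield a fine moduli space.
\item $\s$ is an isometry of every Ricci-flat K\"ahler metric on $X$. For the corresponding K\"ahler form it is smoothly, but not symplectically, isotopic to the identity.
\end{enumerate}
\end{cor}

The threefold is the compactified Jacobian of a pencil of curves of genus two, obtained by gluing two pencils found by Xiao \cite{Xi85}. Differentiable fibre sums of this kind were studied by Baykur and Korkmaz \cite{BK17}.

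A simply connected Calabi--Yau threefold with torsion-free cohomology, fibred in principally polarized abelian surfaces, appears in the recent preprint \cite{SO3}, where it is given a differentiable action of $SO(3)$. That example suggested our choice of $X$, and may well belong to the same family. The argument for Lemma \ref{monodromy}(2) is also taken from there. We give a full construction and use no result of \cite{SO3}; what we claim as new is the isotopy.

The isotopy comes from Kreck's modified surgery \cite{Kr99}. Invariants of mapping tori of the type we use were introduced by Kreck and Su \cite{KS} for six-manifolds with $b_2=1$.

In Section 2 we construct the pencil. In Section 3 we determine the cohomology of $X$ and the equivariant invariants of $\s$. Section 4 gives a numerical criterion for $\s$ to be isotopic to the identity, and Section 5 verifies it. The final section proves the corollary and says what remains open.

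\section{A pencil of curves of genus two}

\subsection{The moduli stack}
Let $\fM$ be the stack of stable curves of genus two with at most one non-separating node. It is smooth. Denote by $\delta_0$ and $\delta_1$ the divisors of curves with a non-separating, respectively separating, node. Let $\EE$ be the Hodge bundle and $\lambda=c_1(\EE)$. We use two classical facts.

First, the Torelli map identifies $\fM\setminus\delta_0$ with the stack of principally polarized abelian surfaces, and $\fM$ with its partial compactification by degenerations of rank one. In particular (\cite{Na73}, \cite{FC90})
\begin{equation}\label{KS}
T_\fM(-\log\delta_0)\cong\Sym^2\EE^\vee .
\end{equation}
Second, for a stable fibration $S\to B$ of genus two over a complete curve, the degrees satisfy (\cite{Mu83})
\begin{equation}\label{mumford}
10\lambda=\delta_0+2\delta_1,\qquad 12\lambda=K_{S/B}^2+\delta_0+\delta_1 .
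\end{equation}

\subsection{The monodromy group}
Let $\Lambda=L_1\oplus L_2$ with $L_i=\ZZ a_i\oplus\ZZ b_i$. Define a unimodular alternating form $\theta$ on $\Lambda$ by
\[
\theta(a_1,a_2)=\theta(b_1,b_2)=0,\qquad
\big(\theta(a_i,b_j)\big)=\begin{pmatrix}3&1\\8&3\end{pmatrix}.
\]
We call the primitive vectors of $L_1$ and of $L_2$ \textbf{vanishing cycles}. Let $\Pi$ be the group generated by the transvections $T_a(v)=v+\theta(v,a)a$, where $a$ is a vanishing cycle.

\begin{lem}\label{monodromy}
Let $\ell$ be a prime.
\begin{enumerate}
\item $\Pi$ has no nonzero invariants or coinvariants on $\Lambda/\ell$.
\item Every $\Pi$-invariant alternating form on $\Lambda/\ell$ is a multiple of $\theta$.
\item $\Pi$ preserves a quadratic refinement of $\theta$ on $\Lambda/2$ with Arf invariant $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The image of $T_a-1$ is spanned by $a$, and the vanishing cycles span $\Lambda$. So there are no coinvariants, and by duality no invariants.

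(2) Write the form as $\theta(\varphi\,\cdot,\cdot)$. Then $\varphi$ is self-adjoint and commutes with each $T_a$. Hence every vanishing cycle is an eigenvector, and $\varphi$ is a scalar on each $L_i/\ell$. The two scalars agree because $\theta(a_1,b_2)=1$.

(3) Take the refinement $\mu$ with $\mu(a_i)=\mu(b_i)=1$. Then $\mu(a_i+b_i)=1$ as well. So $\mu(a)=1$ for every vanishing cycle, which means that $T_a$ preserves $\mu$. The pairs $(a_1,b_1)$ and $(a_2,b_1+b_2)$ form a symplectic basis modulo $2$, and $\mu(b_1+b_2)=0$. Thus the Arf invariant is $1$.
\end{proof}

\subsection{Two modular curves}
Define a complex structure on $\Lambda\otimes\RR$ by $Ja_1=b_1/8$ and $Ja_2=b_2$. The form $\theta(\cdot,J\cdot)$ is symmetric. The real planes $\langle a_1,a_2\rangle$ and $\langle Ja_1,Ja_2\rangle$ are orthogonal for it, and on each it has the positive definite matrix $\left(\begin{smallmatrix}3/8&1\\1&3\end{smallmatrix}\right)$. We thus get a principally polarized abelian surface $A$, in which $V_i=L_i\otimes\RR$ and $V_i^\perp$ are complex lines.

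Fix $i$, and vary the complex structure on $V_i$ while keeping it fixed on $V_i^\perp$. The parameter space is an upper half plane. Since $\theta|_{L_i}$ is three times a unimodular form, the orthogonal projection of $\Lambda$ to $V_i$ lies in $\frac13L_i$. Hence the congruence subgroup $\Gamma(3)\subset SL(L_i)$, extended by the identity on $V_i^\perp$, preserves $\Lambda$.

The group $\Gamma(3)$ acts freely on the half plane, with quotient $\PP^1$ minus four points. It is generated by the stabilizers of the cusps, whose generators are the $T_a$ with $a\in L_i$ primitive. We obtain a family of principally polarized abelian surfaces through $A$. It is isogenous to the product of the Hesse pencil with a fixed elliptic curve.

The local monodromies are transvections in primitive vectors. So the family extends to a morphism
\[
f_i\colon B_i=\PP^1\to\fM
\]
which meets $\delta_0$ transversally at the four cusps and nowhere else. The isogeny gives
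\[
f_i^*\EE^\vee=\ell_i\oplus\ell_i',\qquad \ell_i\cong\hol(-1),\quad \ell_i'\cong\hol,
\]
where the two summands correspond to $V_i$ and $V_i^\perp$.

Under \eqref{KS}, the differential of $f_i$ maps the logarithmic tangent bundle of $B_i$ isomorphically onto $\ell_i^2$. This is the Kodaira--Spencer isomorphism of the modular curve. Hence $f_i$ is unramified, with normal bundle
\begin{equation}\label{normal}
N_i=\ell_i\ell_i'\oplus(\ell_i')^2\cong\hol(-1)\oplus\hol .
\end{equation}

\subsection{Smoothing their union}

\begin{prop}\label{pencil}
There is a smooth projective surface $S$ with a stable genus two fibration $S\to\PP^1$ such that:
\begin{enumerate}
\item the singular fibres are eight irreducible curves with one node, and six unions of two smooth elliptic curves meeting in one point;
\item the monodromy group on $H_1\cong\Lambda$ is $\Pi$, and the cycles which vanish in the irreducible singular fibres are the vanishing cycles defined above;
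\item $\deg\lambda=2$, $K_S^2=2$, $e(S)=10$ and $\chi(\hol_S)=1$;
\item there is a section $\Sigma$ consisting of Weierstrass points.
\end{enumerate}
\end{prop}

\begin{proof}
Glue $B_1$ and $B_2$ at the points corresponding to $A$. This gives a nodal curve $B$, with node $p$, and a map $f\colon B\to\fM$.

The line $V_2$ differs from $V_1$, and from $V_1^\perp$ because $\theta(a_1,b_2)\ne0$. So at $p$ the tangent direction $\ell_2^2$ of $B_2$ has a nonzero component in $\ell_1\ell_1'$. In particular $f$ is unramified. Let $N_f$ be its normal bundle.

The restriction $N_f|_{B_1}$ is the sheaf of sections of $N_1$ with at most a simple pole at $p$ in the direction of $B_2$ \cite[Lemma 2.6]{GHS}. It has degree zero. A section of $N_f|_{B_1}(-p)$ is a section of $N_1$ whose value at $p$ lies in that direction. By \eqref{normal} all sections of $N_1$ lie in $(\ell_1')^2$, and the nonzero ones vanish nowhere. So $N_f|_{B_1}(-p)$ has no sections, and $N_f|_{B_1}$ is trivial. The same holds on $B_2$. Hence $N_f\cong\hol_B^2$.

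Therefore $H^1(N_f)=0$ and $N_f$ is globally generated. It follows that the deformations of $f$ are unobstructed, that the node can be smoothed, and that the evaluation map of the family of smoothings is a submersion. A general smoothing $\PP^1\to\fM$ is then transversal to $\delta_0$ and $\delta_1$ and misses their intersection. Let $S$ be the corresponding family of curves; it is smooth by transversality.

The numbers $\delta_0=8$ and $\deg\lambda=2$ are inherited from $B$, and so is the monodromy. This gives (2). By \eqref{mumford}, $\delta_1=6$ and $K_{S/\PP^1}^2=10$, which gives (1) and (3). Finally, quadratic refinements with Arf invariant $1$ correspond to odd theta characteristics, that is, to Weierstrass points. So (4) follows from Lemma \ref{monodromy}(3).
\end{proof}

\section{The Jacobian threefold and its involution}

\subsection{Construction}
Let $\pi\colon X\to\PP^1$ be the compactified Jacobian of degree one of $S\to\PP^1$. Its fibre over a smooth curve is $\mathrm{Pic}^1$, and its fibre over a reducible curve $E\cup E'$ is $E\times E'$. Over an irreducible nodal curve the fibre parametrizes torsion-free sheaves; it is a $\PP^1$-bundle over an elliptic curve, with two sections glued by a translation. We recall its standard properties (\cite{AK80}, \cite{Al04}).

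\begin{itemize}
\item $X$ is smooth and projective. The Abel map embeds $S$ as a relatively ample divisor $\Theta$, which induces the principal polarization on the smooth fibres.
\item Near each of its eight singular fibres, $\pi$ is topologically the product of a real $2$-torus with an elliptic fibration near a fibre of type $I_1$.
\item Outside a subset of codimension two, $X$ is a torsor under the relative generalized Jacobian. Hence $\omega_{X/\PP^1}=\pi^*\det\EE$.
\item Duality $\mathcal L\mapsto\omega\otimes\mathcal L^\vee$ defines an involution $\s$ of $X$ over $\PP^1$. It is the inversion with respect to the section $\Sigma$, and it restricts to the hyperelliptic involution on $\Theta$.
\end{itemize}

Since $\deg\lambda=2$, the canonical bundle of $X$ is trivial. The involution acts trivially on the base and by $-1$ on the two fibre directions, so it preserves a holomorphic volume form $\Omega$.

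Let $F$ be the class of a fibre of $\pi$. Let $E\subset\Theta$ be a component of one of the reducible curves of the pencil.

\subsection{The cohomology of $X$}

\begin{prop}\label{cohomology}
$X$ is simply connected, its cohomology is torsion-free, and $h^{1,1}=h^{2,1}=2$. The classes $\Theta,F$ form a basis of $H^2(X,\ZZ)$, and $\Sigma,E$ form a basis of $H^4(X,\ZZ)$. With $k=1-\Theta\cdot\Sigma$,
\begin{equation}\label{ring}
F^2=0,\qquad \Theta F=2E,\qquad \Theta^2=2(\Sigma+kE),\qquad c_2(X)=8E .
\end{equation}
Moreover $\s$ acts trivially on $H^*(X,\ZZ)$.
\end{prop}

\begin{proof}
There is a section, so $\pi_1(X)$ is a quotient of $\Lambda$. The vanishing cycles die in it and generate $\Lambda$. Hence $X$ is simply connected.

By the local description of $\pi$, the stalk of $R^j\pi_*\FF_\ell$ at a critical value is the space of local monodromy invariants. The sheaf $R^1\pi_*\FF_\ell$ has Euler characteristic $4(2-8)+3\cdot8=0$. It has no $H^0$ or $H^2$, by Lemma \ref{monodromy}(1), so it has no cohomology at all. The same holds for $R^3\pi_*\FF_\ell$. By Lemma \ref{monodromy}(2), $H^0(R^2\pi_*\FF_\ell)$ has dimension one.

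The Leray spectral sequence now gives $\dim H^2(X,\FF_\ell)\le2$ for all $\ell$. On the other hand,
\[
F\cdot\Sigma=1,\qquad F\cdot E=0,\qquad \Theta\cdot E=K_S\cdot E=1 .
\]
So $H_2(X,\ZZ)\cong\ZZ^2$, with the stated bases, and all cohomology is torsion-free. Every fibre has Euler number zero, so $b_3=6$. Since $H^2$ is spanned by divisors, the Hodge numbers follow.

The involution fixes the four basis classes. Also $H^3(X,\QQ)=H^1(R^2\pi_*\QQ)$, and inversion acts trivially on $R^2\pi_*\QQ$. Thus $\s$ is cohomologically trivial.

Finally, by adjunction $\Theta^3=K_S^2=2$, $\Theta^2F=2$ and $c_2\Theta=e(S)-K_S^2=8$, while $c_2F=0$. These numbers give \eqref{ring}.
\end{proof}

\subsection{The fixed curves}
Put $G=\langle\s\rangle$. The divisors $\Theta$ and $F$ are invariant, so each bundle $\mathcal L=\hol(m\Theta+nF)$ has a natural linearization. Let $\chi^-(\mathcal L)$ be the Euler characteristic of the anti-invariant part of its cohomology.

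\begin{lem}\label{even}
$\chi^-(\mathcal L)$ is even for all $m,n\in\ZZ$.
\end{lem}

\begin{proof}
As $\s$ preserves $\Omega$, its fixed locus is a smooth curve. Write it as $C_-\sqcup C_+$, where $C_-$ is the union of the components contained in $\Theta$. Then $\s$ acts by $\pm1$ on the fibres of $\hol(\Theta)$ over $C_\pm$, and trivially on the fibres of $\hol(F)$ over both curves.

On $S=\Theta$, the fixed locus consists of the Weierstrass curve $C_-$ and of the six separating nodes, which are isolated. At these six points $C_+$ meets $\Theta$ transversally. So
\[
F\cdot C_-=6,\qquad F\cdot C_+=10,\qquad \Theta\cdot C_+=6 .
\]
The quotient $S/G$ is rational and $\chi(\hol_S)=1$, so $\s$ has holomorphic Lefschetz number $1$ on $S$. The fixed point formula reads $1=(6-K_S\cdot C_-)/4$, whence $\Theta\cdot C_-=2$.

A fixed curve of genus $g$ in $X$ has normal bundle of degree $2g-2$. The holomorphic Lefschetz formula on $X$ therefore gives
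\[
\tr\big(\s\mid\chi(\mathcal L)\big)=\tfrac14\big(\mathcal L\cdot C_++(-1)^m\mathcal L\cdot C_-\big)
=\begin{cases}2m+4n,&m\text{ even},\\ m+n,&m\text{ odd}.\end{cases}
\]
By Riemann--Roch, $\chi(\mathcal L)=(m^3+2m)/3+m^2n$. Subtracting,
\[
2\chi^-(\mathcal L)=\begin{cases}(m^2-4)(m+3n)/3,&m\text{ even},\\ (m^2-1)(m+3n)/3,&m\text{ odd}.\end{cases}
\]
In both cases this is divisible by $4$.
\end{proof}

The invariant subvarieties $\Theta,F,E,\Sigma$ have classes in the equivariant cohomology $H^*_G(X,\ZZ)$. We set
\[
x=[\Theta],\qquad y=[F],\qquad z_1=[E],\qquad z_2=[\Sigma]+k[E].
\]
For $\alpha\in H^8_G(X,\ZZ)$, let $\langle\alpha\rangle\in H^2(BG,\ZZ)=\ZZ/2$ be its integral over $X$.

\begin{lem}\label{numbers}
$\langle y^2z_i\rangle=\langle xyz_1\rangle=\langle z_1^2\rangle=\langle xyz_2+x^2z_1\rangle=0$.
\end{lem}

\begin{proof}
The class $y$ is pulled back from $\PP^1$, on which $G$ acts trivially. So $y^2=0$ and $y|_E=0$. The normal bundle of $E$ has an equivariantly trivial quotient, so $z_1^2=0$. This proves the first three assertions.

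Let $t$ be the generator of $H^2(BG,\ZZ)$. The curve $\Sigma$ lies in $C_-$, so on it $x=t+(\Theta\cdot\Sigma)[\mathrm{pt}]$ and $y=[\mathrm{pt}]$. Hence $\langle xyz_2\rangle=t$.

On $E$ there are four fixed points, three on $C_-$ and one on $C_+$. The class $x$ restricts to $t$ at the first three and to $0$ at the last. Localization gives $\langle x^2z_1\rangle=3t=t$.
\end{proof}

\section{A criterion for isotopy}

Let $M=(X\times S^1)/G$, where $G$ acts antipodally on $S^1$. This is the mapping torus of $\s$. Since $\s$ is cohomologically trivial, the Wang sequences
\[
0\to H^{j-1}(X)\to H^j(M)\to H^j(X)\to0
\]
are exact, and $M$ has torsion-free cohomology. Coefficients are integral unless stated otherwise.

The manifold $M$ lies in the Borel construction $X_G=(X\times S^\infty)/G$, so $x,y,z_1,z_2$ restrict to $M$. For a spin manifold we write $q=p_1/2$ for the spin characteristic class. On $M$ it is the restriction of $-c_2(T_X)\in H^4_G(X)$.

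An equivariant class which vanishes on $X$ is killed by $2$, and therefore vanishes on $M$. So \eqref{ring} shows that the four classes
\begin{equation}\label{relations}
r=y^2,\qquad s=q+4xy,\qquad u=xy-2z_1,\qquad v=x^2-2z_2
\end{equation}
are zero in $H^4(M)$.

By a \textbf{filling} we mean a compact spin $8$-manifold $W$ with boundary $M$, together with extensions of $x,y,z_1,z_2$ to $W$. The classes \eqref{relations} on $W$ then lift to $H^4(W,M)$, and their products are well-defined integers.

\begin{prop}\label{criterion}
Suppose that there is a filling $W$ with
\begin{enumerate}
\item[(a)] $\sign W=0$ and $r^2=rs=s^2=0$,
\item[(b)] $ru\equiv rv\equiv uv\equiv0\pmod 2$,
\item[(c)] $u^2\equiv v^2\equiv0\pmod4$.
\end{enumerate}
Then $\s$ is $C^\infty$-isotopic to the identity.
\end{prop}

\begin{proof}
We modify $W$ until the inclusion of a fibre $X\subset W$ is a homotopy equivalence.

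\emph{Step 1: surgery below the middle dimension.}
The classes $x,y$ and the spin structure define a map from $W$ to $Y=(\CC\PP^\infty)^2\times B\mathrm{Spin}$. By surgery on interior spheres of dimension at most three we make this map $4$-connected \cite[\S3]{Kr99}. The classes $z_i$ extend over the trace, which has handles of index at most four. So the hypotheses are preserved.

Now $W$ is simply connected, $H_2(X)\cong H_2(W)$, $H_3(W)=0$, and $H_4(W)\to H_4(Y)$ is onto. By duality $H_4(W)$ is free and $H_4(M)\to H_4(W)$ is injective. The quotient $V=H_4(W)/H_4(M)$ is identified with the kernel of $H^4(W)\to H^4(M)$, which is $\mathrm{Hom}(V,\ZZ)$. Thus $V$ is a unimodular lattice of signature zero, containing $r,s,u,v$.

The group $H^4(Y)$ has the basis $y^2,s,xy,x^2$. Hence $(r,s)\colon V\to\ZZ^2$ is onto. Also $s$ is a characteristic vector, because $q$ reduces modulo $2$ to the fourth Wu class.

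\emph{Step 2: a Lagrangian in $V$.}
We claim that there is an isotropic direct summand $U\subset V$ of half rank with
\[
r,s\in U,\qquad u,v\in U+2V .
\]
By (a), $I=\langle r,s\rangle$ is a primitive isotropic sublattice. The lattice $V'=I^\perp/I$ is even and unimodular of signature zero, hence a sum of hyperbolic planes. Adding copies of $S^4\times S^4$ to $W$, we may assume that there are at least three of them.

The products of $u$ and $v$ with $r$ are even by (b). Their products with $s$ are even by (c), since $s$ is characteristic. After changing $u,v$ by elements of $2V$, which does not affect (b) and (c), they lie in $I^\perp$.

Suppose that $u\notin2V'$. Then $u$ is congruent modulo $2V'$ to a primitive vector whose square is divisible by $4$. Primitive vectors of equal square in $V'$ are equivalent under $O(V')$ \cite{Wa62}. So this vector has the form $e+2jf$ for a hyperbolic pair $e,f$, and $u\equiv e$ modulo $2V'$. Since $uv$ is even, we can change $v$ by an even multiple of $f$ to make it orthogonal to $e$. Now repeat the argument for $v$ in $e^\perp/e$. (A vector which is zero modulo $2$ is simply skipped.) Extending the resulting isotropic sublattice to one of half rank proves the claim.

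\emph{Step 3: representing it by spheres.}
Let $w\in H_4(W)$ map into $U$. Then $r(w)=s(w)=0$, and $u(w),v(w)$ are even. So $xy(w)$ and $x^2(w)$ are even.

On $H_4(X)$ the classes $r,s$ vanish, while $(xy,x^2)=(2z_1,2z_2)$ maps $H_4(X)$ isomorphically onto $(2\ZZ)^2$. Hence there is a unique way to change $w$ by an element of $H_4(X)$ so that it maps to zero in $H_4(Y)$.

Let $\widetilde U\subset H_4(W)$ be the subgroup of the elements so obtained. It is isotropic. It maps isomorphically onto the preimage of $U$ in $H_4(W)/H_4(X)$, which is a direct summand. Since $H_4(M)/H_4(X)\cong H_3(X)$, its rank is $\frac12\operatorname{rank}V+b_3(X)$.

The relative Hurewicz theorem gives $\pi_5(Y,W)\cong H_5(Y,W)$. So a basis of $\widetilde U$ is represented by $4$-spheres which are null-homotopic in $Y$. As all intersection numbers vanish, the Whitney trick makes these spheres embedded and disjoint. Their normal bundles are stably trivial with Euler number zero, hence trivial.

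\emph{Step 4: surgery in the middle dimension.}
Let $X_0,X_1\cong X\times[0,1]$ be the parts of $M$ over two disjoint arcs of the circle. Regard $W$ as a cobordism from $X_0$ to $X_1$ which is a product along the sides.

By Step 1 and duality, $H_j(W,X_i)=0$ for $j\neq4$, and the pairing of $H_4(W,X_0)$ with $H_4(W,X_1)$ is perfect. The sequence
\[
0\to H_4(W)/H_4(X)\to H_4(W,X_i)\to H_3(X)\to0
\]
shows that $H_4(W,X_i)$ has rank $\operatorname{rank}V+2b_3(X)$, and that $\widetilde U$ is a direct summand of half that rank. Therefore intersection with $\widetilde U$ gives exact sequences
\[
0\to\widetilde U\to H_4(W,X_i)\to\mathrm{Hom}(\widetilde U,\ZZ)\to0 .
\]

Let $W^\circ$ be the complement of tubular neighbourhoods of our spheres. The last sequences give $H_4(W^\circ,X_i)=\widetilde U$, and $H_j(W^\circ,X_i)=0$ for $j\le3$. The manifold $W'$ obtained by surgery on the spheres thus has $H_j(W',X_i)=0$ for $j\le4$, and by duality for all $j$. It is simply connected, so it is a relative $h$-cobordism.

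By the $h$-cobordism theorem, $W'$ is a product, compatibly with the product structure along the sides. Restricting to $X_1$, we get a diffeomorphism of $X\times[0,1]$ which is the identity on one end and $\s$ on the other. Cerf's theorem \cite{Ce70} states that pseudo-isotopic diffeomorphisms of a closed simply connected manifold of dimension at least five are isotopic. This finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to find a filling as in Proposition \ref{criterion}. We close up an arbitrary filling to an orbifold, and show by the index theorem that its characteristic numbers are those of a closed spin manifold. We then subtract that manifold.

\subsection{Closed spin manifolds}
Let $N$ be a closed oriented $8$-manifold or orbifold with classes $x,y$ of degree two. Put $q=p_1/2$ and $\xi=mx+ny$, and consider the polynomial
\[
P_N(m,n)=\int_Ne^{\xi}\hat A(N)=\int_N\Big(\hat A_2+\frac{\xi^4-q\,\xi^2}{24}\Big).
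\]
It is even, meaning $P_N(-m,-n)=P_N(m,n)$, and has degree at most four. If $L_2$ denotes Hirzebruch's signature class, then $q^2=224\hat A_2+L_2$. So $P_N$ and $\int_NL_2$ determine the integrals of all monomials in $x,y,q$.

\begin{lem}\label{closed}
Let $P$ be an even polynomial of degree at most four which is integer-valued on $\ZZ^2$, and let $d\in\ZZ$. There is a closed spin $8$-manifold $N$, with classes $x,y\in H^2(N,\ZZ)$, such that $P_N=P$ and $\sign N=d$.
\end{lem}

\begin{proof}
The pairs $(P,d)$ which occur form a group. The plane $\mathbb H\PP^2$ realizes $(0,1)$, so we may ignore $d$. A spin $8$-manifold with $\hat A=1$ \cite{MK58} realizes the constant $1$.

Let $l_j$ be integral linear forms in $m,n$. The spin manifolds $(S^2)^4$, $S^2\times\CC\PP^3$ and the complex quadric fourfold $Q$ realize, respectively,
\[
l_1l_2l_3l_4,\qquad \frac{l_1(l_2^3-l_2)}6,\qquad \frac{l_1^2(l_1^2-1)}{12}.
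\]
The first two together realize $l_1l_2$.

Write the quartic part of $P$ as $\sum\nu_{ij}m^in^j/(i!\,j!)$. The $\nu_{ij}$ are finite differences of $P$, hence integers. The numbers $\nu_{40},\nu_{22},\nu_{04}$ are central differences at the origin with an even middle coefficient. Since $P$ is even, they are even.

Using $Q$ with $l_1=m+n$, $m$ and $n$, we can make these three numbers zero. Using $S^2\times\CC\PP^3$, we can then make $\nu_{31}=\nu_{13}=0$. What remains is an even integer-valued polynomial of degree at most two. It has integer coefficients, so it is realized.
\end{proof}

\begin{lem}\label{bounds}
With either spin structure, $M$ has a filling.
\end{lem}

\begin{proof}
In the Atiyah--Hirzebruch spectral sequence for $\Omega^{\mathrm{Spin}}_*((\CC\PP^\infty)^2)$, the only nonzero term of total degree seven is $E^2_{6,1}=H_6(\,\cdot\,,\FF_2)$. The differentials $d_2$ into and out of it are dual to $Sq^2$ \cite{Te93}. On $H^6(\,\cdot\,,\FF_2)$ the kernel of $Sq^2$ is spanned by $x^2y+xy^2=Sq^2(xy)$. So this term dies, and the bordism group is zero.

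Hence $M$ bounds a spin manifold $W$ over which $x,y$ extend. After surgery as in Step 1 above, $H^5(W,M)=H_3(W)=0$. Then $z_1,z_2$ extend too.
\end{proof}

\subsection{Closing up a filling}
Let $D\subset\CC$ be the unit disc, with coordinate $\zeta$, and let $G$ act on $X\times D$ by $(\s,-1)$. The quotient $W_0$ is a complex orbifold with boundary $M$.

Give $W_0$ the $\mathrm{spin}^c$ structure of its complex structure, twisted by the sign character of $G$. The determinant line bundle is still the anticanonical bundle. It has the invariant section $\Omega^{-1}\otimes\zeta\partial_\zeta$, which vanishes simply along $\zeta=0$ and nowhere else. This section determines a spin structure on $M$.

Choose a filling $W$ for this spin structure, oriented so that
\[
N=W\cup_MW_0
\]
is a closed $\mathrm{spin}^c$ orbifold. The line bundles with classes $x,y$ on the two pieces glue to orbifold line bundles on $N$.

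\begin{lem}\label{index}
$P_N$ is integer-valued, and $\int_NL_2=\sign W$.
\end{lem}

\begin{proof}
By Kawasaki's theorems (\cite{Ka78}, \cite{Ka81}), the index of a twisted Dirac operator or of the signature operator on an orbifold is the usual integral plus a term which depends only on a neighbourhood of the singular locus. We find this term by comparison with $(X\times\PP^1)/G$, which is a union of two copies of $W_0$.

Let $\epsilon$ be the term contributed by $W_0$ to the Dirac operator twisted by $\mathcal L=\hol(m\Theta+nF)$. On $(X\times\PP^1)/G$ the index is $\chi^-(\mathcal L)$, because of the sign character. Hence
\[
\chi^-(\mathcal L)=\tfrac12\chi(\mathcal L)+2\epsilon .
\]
On $N$, the determinant class $c$ is rationally dual to $\frac12[X]$, and $c^2=0$. The index on $N$ is therefore
\[
\int_Ne^{\xi+c/2}\hat A(N)+\epsilon=P_N(m,n)+\tfrac14\chi(\mathcal L)+\epsilon=P_N(m,n)+\tfrac12\chi^-(\mathcal L).
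\]
By Lemma \ref{even}, $P_N(m,n)$ is an integer.

On $(X\times\PP^1)/G$ both the signature and the integral of $L_2$ vanish. So the local term for the signature is zero, and $\int_NL_2=\sign N$. The rational intersection form of $W_0$ is zero, so $\sign N=\sign W$.
\end{proof}

We also need the products involving the $z_i$. The space $T=W\cup_MX_G$ has the rational cohomology of $N$. It carries the integral classes $x,y$, and by Mayer--Vietoris also integral classes $z_1,z_2$ extending those on the two pieces.

\begin{lem}\label{half}
Let $\alpha\in H^8(T,\ZZ)$. Then $\int_N\alpha\in\frac12\ZZ$, and this number is an integer if and only if $\langle\alpha|_{X_G}\rangle=0$.
\end{lem}

\begin{proof}
Map $D$ to a hemisphere of $S^2\subset S^\infty$. This gives a map $X\times D\to X_G$ which covers $M$ twice on the boundary. Then $2[W]+[X\times D]$ is an integral cycle in $T$ representing $2[N]$. Modulo $2$ it is the fundamental cycle of the part of $X_G$ over $\RR\PP^2\subset BG$. The value of $\alpha$ on the latter is $\langle\alpha|_{X_G}\rangle$.
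\end{proof}

\subsection{End of the proof}
By Lemmas \ref{closed} and \ref{index}, we can add to $W$ a closed spin manifold so that $P_N=0$ and $\sign W=0$. We take $z_1=z_2=0$ on the new component. Then every monomial of degree eight in $x,y,q$ has integral zero over $N$.

The classes $r,s,u,v$ vanish rationally on $W_0$. Their products on $W$ may therefore be computed on $N$. This gives $r^2=rs=s^2=0$, which is condition (a). For the other products we find
\begin{align*}
ru&=-2\int_Ny^2z_1, & rv&=-2\int_Ny^2z_2,\\
u^2&=4\int_N(z_1^2-xyz_1), & v^2&=4\int_N(z_2^2-x^2z_2),
\end{align*}
\[
uv=-2\int_N(xyz_2+x^2z_1)+4\int_Nz_1z_2 .
\]
By Lemmas \ref{numbers} and \ref{half}, the numbers $ru,rv,uv,v^2$ are even and $u^2$ is divisible by $4$. So (b) holds, and so does (c), except that possibly $v^2\equiv2\pmod4$.

In that case add to $W$ the quadric $Q$, with $x$ the hyperplane class $h$ and $y=z_i=0$. Add also two copies of $\mathbb H\PP^2$ with reversed orientation and with $x=y=z_i=0$. On $Q$ one has $q=h^2$, $h^4=2$ and $\sign Q=2$. On $\mathbb H\PP^2$ one has $q^2=\sign=1$. On all three components $r=u=0$ and $s=q$. Thus $v^2$ increases by $2$, and the other numbers in (a), (b), (c) do not change.

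Proposition \ref{criterion} now shows that $\s$ is isotopic to the identity. Together with Proposition \ref{cohomology}, this proves Theorem \ref{main}. \qed

\section{Consequences and remarks}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) As $X$ has no vector fields, $G$ acts on the Kuranishi family of $X$. It acts trivially on the tangent space $H^1(T_X)\cong H^{2,1}(X)$ of the base, hence on the base. So $\s$ extends to an involution of every nearby fibre. Under a differentiable trivialization of the family, this involution is isotopic to $\s$.

(2) The bundle $(X\times\CC^*)/G\to\CC^*/\{\pm1\}$ has monodromy $\s$. It is differentiably trivial by Theorem \ref{main}. It is not holomorphically trivial, because $\Aut(X)$ is discrete. It therefore carries a marking with constant classifying map, without being a product.

(3) The involution fixes every K\"ahler class, and each class contains a unique Ricci-flat K\"ahler metric. Since $X$ is simply connected, a symplectic isotopy would be Hamiltonian. But a closed symplectic manifold with $c_1=0$ has no nontrivial Hamiltonian diffeomorphism of finite order \cite{AS23}.
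\end{proof}

\begin{remark}
On an elliptic surface, inversion along the fibres changes the sign of the holomorphic $2$-forms. This is why only translations survive in \cite{CS26} when $p_g>0$. For a fibration in abelian surfaces, inversion acts trivially on the even cohomology of the fibres. Lemma \ref{monodromy}(1) ensures that their odd cohomology contributes nothing to the cohomology of $X$.
\end{remark}

\begin{remark}
The proof does not exhibit the isotopy, and it uses the $h$-cobordism and pseudo-isotopy theorems, which are not available for surfaces. It does not decide whether all surfaces of general type are rigidified. Nor does it decide the corresponding question for irreducible holomorphic symplectic manifolds.
\end{remark}

\end{document}
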